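\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{system}{System}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\bL{\mathbb{L}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\sT{\mathsf{T}}
\def\d{{\rm d}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title{Well-posedness and regularity by transport noise for the\\ 2D and 3D semigeostrophic equations}
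\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the semigeostrophic equations with density bounded away from zero and infinity, there is no uniqueness theorem for weak solutions and no global regularity theorem. We prove both after adding a spatially rough transport noise of Kraichnan type, of arbitrarily small intensity. The result holds on the torus in dimensions two and three, for every measurable initial density in this class, and a single noise works for all data. The solution is unique in law and pathwise, its law is equivalent to that of a passive scalar, and its Monge--Amp\`ere potential is $C^2$ at all positive times. Following Galeati and Luo, we absorb the nonlinearity into the noise by Girsanov's theorem. Two estimates make this possible: a H\"older estimate for scalars advected by the noise, and a Sobolev estimate for the Monge--Amp\`ere equation which is sublinear in the H\"older norm of the density.
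\end{abstract}

\section{Introduction}

We study the periodic semigeostrophic equations in dual variables, in dimension $d\in\{2,3\}$:
\begin{equation}\label{eq:SG}
\begin{cases}
\partial_t\rho+\dv(\rho U)=0,\qquad U=J(x-\nabla P),\\
\det D^2P=\rho,\qquad P\text{ convex},\quad \phi:=P-|x|^2/2\text{ periodic}.
\end{cases}
\end{equation}
Here $J(v_1,v_2)=(-v_2,v_1)$ if $d=2$, and $J(v_1,v_2,v_3)=(-v_2,v_1,0)$ if $d=3$. The system models large-scale atmospheric flows and the formation of fronts \cite{Hos}. The map $\nabla P$ is the optimal transport from $\rho$ to the uniform measure, so the divergence free field $U=U[\rho]$ is a function of $\rho$. Thus \eqref{eq:SG} is an active scalar equation with a fully nonlinear constitutive law. Its natural class of densities is
\[
\cD_\Lambda:=\Big\{f\in L^\infty(\T^d):\ \Lambda^{-1}\le f\le\Lambda,\ \int f=1\Big\},\qquad \Lambda>1.
\]
The deterministic theory can be summarized as follows; see \cite{Fig} for a survey.
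\begin{itemize}
\item Global weak solutions exist, by Benamou and Brenier \cite{BB} and, on the torus, Loeper \cite{Loe}. For $d=2$ and $\rho_0\in\cD_\Lambda$ they yield weak solutions in the physical variables \cite{ACDF}.
\item If $\rho_0\in \cD_\Lambda$ is H\"older continuous, a H\"older solution exists for a short time, and it is unique among H\"older solutions \cite{Loe}. Weak--strong uniqueness holds under a uniform convexity condition \cite{FT}.
\item For $\rho\in\cD_\Lambda$ the velocity belongs to $C^\beta\cap W^{1,1+\delta}$ for some $\beta,\delta>0$ \cite{Caf2,DFS}. By Wang's examples \cite{Wang}, these exponents must degenerate as $\Lambda\to\infty$. So the velocity is far from the log-Lipschitz regularity on which Yudovich's theorem for 2D Euler rests.
\end{itemize}
Two basic questions are left unanswered by these results: whether weak solutions in $\cD_\Lambda$ are unique, and whether regular solutions stay regular. We show that a transport noise gives a positive answer to both.

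\begin{system}[Stochastic semigeostrophic equations]\label{sys}
Given $\rho_0\in\cD_\Lambda$, find a $\cD_\Lambda$-valued process $\rho$ such that
\begin{equation}\label{eq:SSG}
\d\rho+\dv(\rho\,U[\rho])\,\d t+\circ\,\d W\cdot\nabla\rho=0.
\end{equation}
\end{system}

The noise $W$ is Brownian in time, and homogeneous and divergence free in space. Its Fourier mode $k$ has variance $g(|k|)$. We have in mind two families, in which the intensity $\eps>0$ is arbitrary:
\begin{align}
g(r)&=\eps^2r^{-d-2\alpha}, &&0<\alpha<1/2,\label{eq:K}\\
g(r)&=\eps^2r^{-d}\log^{-2\gamma}(e+r), &&\gamma>1/2.\label{eq:L}
\end{align}
The first is the Kraichnan noise, which is H\"older continuous of any order below $\alpha$. The second is the logarithmic noise used in \cite{GL}. As in that paper, the equation is understood in It\^o form (Definition \ref{def}). We compare \eqref{eq:SSG} with the passive scalar equation
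\begin{equation}\label{eq:PS}
\d\theta+\circ\,\d W\cdot\nabla\theta=0,\qquad\theta_0=\rho_0.
\end{equation}

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$, $\Lambda>1$ and $s\in(0,1)$. There is $\alpha_0=\alpha_0(d,\Lambda,s)>0$ with the following property. Let $W$ be given by \eqref{eq:K} with $\alpha\le\alpha_0$, or by \eqref{eq:L}. Then for every $\rho_0\in\cD_\Lambda$ and $T>0$:
\begin{itemize}
\item[a)] System \ref{sys} has a weak solution on $[0,T]$, which is unique in law. Its law is equivalent to that of the solution to \eqref{eq:PS}, and both relative entropies are bounded uniformly in $\rho_0$.
\item[b)] Every solution satisfies $\E\|\rho_t\|_{C^s}^2\le C/(t\wedge1)$ and, almost surely,
\[
\rho\in C\big((0,T];C^s\big),\qquad \phi\in L^\infty_{\rm loc}\big((0,T];C^{2,s}\big).
\]
\item[c)] Pathwise uniqueness holds, and the solution is strong. The map $\rho_0\mapsto\rho$ is continuous in probability from $\cD_\Lambda\subset H^{-1}$ to $C([0,T];H^{-1})$.
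\end{itemize}
\end{theorem}

The noise \eqref{eq:L} works for all $\Lambda$ and $s$ at once. By c), the solutions on different intervals agree and define a global one. By b), $\nabla P_t$ is a $C^1$ diffeomorphism for every $t>0$, so no front forms, and any front present in the data disappears immediately.

The roughness of $W$ is essential for b). A smooth noise would only rearrange $\rho_0$, whereas here a density taking two values becomes continuous. The theorem makes no claim about the deterministic system \eqref{eq:SG}.

\subsection{Strategy of proof}

The method of Galeati and Luo \cite{GL} starts from the observation that $U$ and $W$ enter \eqref{eq:SSG} only through $\tilde W=W+\int_0^\cdot U\,\d t$. If
\begin{equation}\label{eq:CM}
\int_0^T\|U[\rho_t]\|_\cH^2\,\d t<\infty\quad\text{a.s.},
\end{equation}
where $\cH$ is the Cameron--Martin space of the noise, then a localized change of measure turns $\tilde W$ into a copy of $W$. Under the new measure $\rho$ solves the linear equation \eqref{eq:PS}, whose uniqueness follows from a closed equation for its energy spectrum. This reduction uses no stability property of $\rho\mapsto U[\rho]$, so it is well suited to a Monge--Amp\`ere coupling.

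The difficulty is \eqref{eq:CM}. For the noise \eqref{eq:K} it asks for $U\in L^2_tH^{d/2+\alpha}$, while the bounds on $\rho$ give barely more than $U\in W^{1,1}$. The missing regularity has to come from the noise. It is provided by the next result, which concerns the linear equation
\begin{equation}\label{eq:lin}
\d\rho+\dv F\,\d t+\circ\,\d W\cdot\nabla\rho=0.
\end{equation}
Assumption \ref{ass} below holds for \eqref{eq:K} with the same $\alpha$, and for \eqref{eq:L} with every $\alpha$.

\begin{theorem}\label{thm:holder}
For $d\in\{2,3\}$ and $\eta\in(0,1/2)$ there is $\alpha_1=\alpha_1(d,\eta)>0$ with the following property. Let Assumption \ref{ass} hold with $\alpha\le\alpha_1$, and let $\rho$ be any solution to \eqref{eq:lin} on $[0,T]$ with $|\rho|,|F|\le M$. Then $\rho\in C((0,T];C^{1-\eta})$ almost surely, and
\[
\E\|\rho_t\|_{C^{1-\eta}}^2\le \frac{C}{t\wedge1},\qquad 0<t\le T,
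\]
where $C$ depends only on $\eta$, $M$ and the noise.
\end{theorem}

The bound $1/t$ is not integrable at $t=0$. To reach \eqref{eq:CM} we therefore need to control $U$ by a power strictly less than one of the H\"older norm of $\rho$. Write $\phi_f$ for the periodic potential associated with $f\in\cD_\Lambda$, and $\beta=\beta(d,\Lambda)\in(0,1)$ for Caffarelli's exponent (see Theorem \ref{thm:caf}).

\begin{proposition}\label{prop:MA}
Let $d\in\{2,3\}$ and let $f,f'\in\cD_\Lambda$ be H\"older continuous. With constants depending only on $d$ and $\Lambda$,
\begin{align}
\|\nabla(\phi_f-\phi_{f'})\|_{L^{3/2}}&\lesssim\big(1+\|\phi_f\|_{H^{5/2}}+\|\phi_{f'}\|_{H^{5/2}}\big)\,\|f-f'\|_{H^{-1/2}},\label{eq:stab}\\
\|\phi_f\|_{H^{5/2+\beta/8}}&\lesssim\|f\|_{C^{1-\beta/256}}^{\,1-\beta/4}.\label{eq:sub}
\end{align}
\end{proposition}

Theorem \ref{thm:holder} and \eqref{eq:sub} give \eqref{eq:CM} for every weak solution. Girsanov's theorem then yields existence as well as uniqueness in law. The same bound, together with \eqref{eq:stab} and the spectral equation, gives pathwise uniqueness.

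Section \ref{sec:pre} describes the noise and the notion of solution. Section \ref{sec:lin} treats the linear equation, Section \ref{sec:main} proves Theorem \ref{thm:main}, and Section \ref{sec:MA} proves Proposition \ref{prop:MA}. Section \ref{sec:open} lists some open problems.

\subsection{Relations with the existing literature}

\emph{Girsanov transform and transport noise.} The reduction to a linear equation was proposed by Flandoli \cite{Fla}, who attributes it to Malliavin. It was carried out for a Leray-$\alpha$ model in \cite{BBF}, and for the logEuler and hypodissipative Navier--Stokes equations in \cite{GL}. In those works \eqref{eq:CM} follows from energy-type bounds. The closest precedent for our use of it is \cite{GLP}, where Galeati, Luongo and Pappalettera study the smoothing effect of the noise on 2D active scalars and prove that stochastic 2D Euler is equivalent in law to a passive scalar. The localization and entropy arguments in Section \ref{sec:main} are standard; see \cite{Fer,Leh}.

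\emph{Anomalous regularization.} Coghi and Maurelli \cite{CM} discovered that Kraichnan noise dissipates the $H^{-1}$ norm and deduced pathwise uniqueness for 2D Euler. Lemma \ref{lem:spec} is a lattice version of their estimate, and Section \ref{sec:path} follows their scheme. Regularization in $L^2$-based spaces for passive scalars is developed in \cite{GGM,DGP}. For further results on 2D active scalars see \cite{BG,LT}. Theorem \ref{thm:holder} requires high moments instead. It agrees with the prediction of Gaw\k{e}dzki and Kupiainen \cite{GK} that each structure function scales almost normally when the noise exponent is small. Armstrong, Bou-Rabee and Kuusi \cite{ABK} prove H\"older estimates in a similar perturbative regime, for time-independent random drifts and by different methods. We know of no earlier result on regularization by noise for the semigeostrophic equations.

\emph{Estimates for the Monge--Amp\`ere equation.} Caffarelli's $C^{2,s}$ estimate \cite{Caf1} depends on $\|f\|_{C^s}$ superlinearly \cite{FJM}, so it does not give \eqref{eq:CM}. We start instead from the classical twice-differentiated equation. Its integrated form was used by Kolesnikov \cite{Kol} to obtain Sobolev bounds for optimal maps. The linearization behind \eqref{eq:stab} is familiar from \cite{Loe,ACDF}.

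\subsection{Notations and conventions}

The torus $\T^d=(\R/2\pi\Z)^d$ carries the normalized Lebesgue measure. We write $\<\cdot,\cdot\>$ for the $L^2$ pairing, $\hat f(k)=\int fe^{-ik\cdot x}$ and $\|f\|_{H^r}^2=\sum_k(1\vee|k|)^{2r}|\hat f(k)|^2$. We set $\bL^p=L^p(\Omega\times\T^d)$. Filtrations satisfy the usual conditions, and $a\lesssim b$ means $a\le Cb$.

Fix a smooth radial $\chi:\R^d\to[0,1]$, equal to $1$ on $\{|\xi|\le1\}$ and to $0$ on $\{|\xi|\ge2\}$. Let $S_j$ be the Fourier multiplier $\chi(2^{-j}k)$. Put $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$ for $j\ge1$. For $j\ge1$ the symbol of $\Delta_j$ is supported in $\{2^{j-1}\le|k|\le2^{j+1}\}$, and
\[
\Delta_jf(x)=\int_{\R^d}\psi_j(z)f(x-z)\,\d z=\int_{\T^d}\Psi_j(x-y)f(y)\,\d y.
\]
Here $\psi_j=2^{jd}\psi(2^j\cdot)$ for a Schwartz function $\psi$, and $\Psi_j$ is a trigonometric polynomial with $\|\nabla\Psi_j\|_{L^2}^2\lesssim2^{j(d+2)}$. We use Bernstein's inequalities and the identification $C^s=B^s_{\infty,\infty}$, $0<s<1$, without further comment.

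\section{Preliminaries}\label{sec:pre}

\subsection{Structure of the noise}

For $k\ne0$ let $\Pi_k$ be the orthogonal projection onto $k^\perp$. Choose one vector $k$ from each pair $\pm k\in\Z^d\setminus\{0\}$, and let $a$ run through an orthonormal basis of $k^\perp$. Enumerate the fields
\[
\sqrt{2g(|k|)}\,a\cos(k\cdot x),\qquad\sqrt{2g(|k|)}\,a\sin(k\cdot x)
\]
as $(\sigma_m)_{m\ge1}$, and call $k_m$ the wave vector of $\sigma_m$. The noise is $W=\sum_m\sigma_mB^m$, where $B=(B^m)_m$ is a sequence of independent Brownian motions. For any set $E\subset(0,\infty)$ and any $V\in L^1(\T^d;\mathbb C^d)$,
\begin{gather}
\sum_{|k_m|\in E}\sigma_m(x)\otimes\sigma_m(y)=Q_E(x-y),\qquad Q_E(z):=\sum_{|k|\in E}g(|k|)\Pi_k\cos(k\cdot z),\label{eq:cov}\\
\sum_{|k_m|\in E}\Big|\int\sigma_m\cdot V\Big|^2=\sum_{|k|\in E}g(|k|)\,|\Pi_k\hat V(k)|^2.\label{eq:pars}
\end{gather}
The lattice is invariant under permutations and sign changes of the coordinates, so
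\begin{equation}\label{eq:iso}
Q_E(0)=\frac{d-1}{d}\sum_{|k|\in E}g(|k|)\,I.
\end{equation}
We define $\kappa$ by $Q_{(0,\infty)}(0)=2\kappa I$. Two quantities describe the noise at frequency $R\geq1$:
\[
\fa(R):=R^{-2}\sum_{0<|k|\le R}|k|^2g(|k|),\qquad\fb(R):=\sum_{|k|>R}g(|k|).
\]
The first measures the strain due to the large scales. The second measures the diffusivity due to the small scales.

\begin{assumption}\label{ass}
Let $\alpha\in(0,1/2)$. The function $g:[1,\infty)\to(0,\infty)$ is nonincreasing, $\sum_{k\neq0}g(|k|)<\infty$, and for some $c,R_0>0$,
\[
g(r)\ge c\,r^{-d-2\alpha}\quad(r\ge1),\qquad\fa(R)\le2\alpha\,\fb(R)\quad(R\ge R_0).
\]
\end{assumption}

For \eqref{eq:K}, comparison with integrals gives $\fa(R)/\fb(R)\to\alpha/(1-\alpha)<2\alpha$. For \eqref{eq:L} it gives $\fa(R)/\fb(R)\lesssim1/\log R$, so the assumption holds for every $\alpha$. Assumption \ref{ass} implies
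\begin{equation}\label{eq:ab}
\fb(R)\gtrsim R^{-2\alpha},\qquad R^dg(R)\le C_d\,\fa(R).
\end{equation}
A divergence free field $v\in L^2$ with zero mean has a unique orthogonal expansion $v=\sum_mh^m\sigma_m$. Its Cameron--Martin norm satisfies
\begin{equation}\label{eq:H}
\|v\|_\cH^2:=\sum_m|h^m|^2=\sum_{k\ne0}\frac{|\hat v(k)|^2}{g(|k|)}\lesssim\|v\|_{H^{d/2+\alpha}}^2.
\end{equation}

\subsection{Solution concepts and equations in It\^o form}

We use the following classical result of Caffarelli \cite{Caf1,Caf2}, in the periodic form due to Cordero-Erausquin \cite{CE}.

\begin{theorem}\label{thm:caf}
For $f\in\cD_\Lambda$ there is a unique $\phi_f\in C^1(\T^d)$ with zero mean such that $|x|^2/2+\phi_f$ is convex and $x\mapsto x+\nabla\phi_f(x)$ pushes $f\,\d x$ forward to $\d x$. There are $\beta\in(0,1)$ and $C$, depending only on $d$ and $\Lambda$, such that $\|\phi_f\|_{C^{1,\beta}}\le C$. If $f\in C^{n,s}$ with $n\ge0$ and $s\in(0,1)$, then $\phi_f\in C^{n+2,s}$, with norm bounded in terms of $d,n,s,\Lambda$ and $\|f\|_{C^{n,s}}$, and $\det(I+D^2\phi_f)=f$.
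\end{theorem}

We give $\cD_\Lambda$ the topology of $H^{-1}$, which coincides on it with the weak-$*$ topology. By uniqueness and the Arzel\`a--Ascoli theorem, $f\mapsto\phi_f$ is continuous from $\cD_\Lambda$ to $C^1$. The field $U[f]=-J\nabla\phi_f$ is divergence free, has zero mean, and is bounded uniformly in $f$.

\begin{definition}\label{def}
Let $B$ be a sequence of independent Brownian motions on a filtered probability space. Let $F$ be a bounded progressively measurable vector field and $\tau\le T$ a stopping time. A bounded adapted process $\rho$, with continuous paths in $H^{-1}$, solves \eqref{eq:lin} on $[0,\tau]$ if for every $\varphi\in C^\infty(\T^d)$, almost surely for $t\le\tau$,
\[
\<\rho_t,\varphi\>=\<\rho_0,\varphi\>+\int_0^t\big(\<F_r,\nabla\varphi\>+\kappa\<\rho_r,\Delta\varphi\>\big)\d r+\sum_m\int_0^t\<\rho_r\sigma_m,\nabla\varphi\>\,\d B^m_r.
\]
A solution to System \ref{sys} is a $\cD_\Lambda$-valued solution with $F=\rho U[\rho]$. A solution to \eqref{eq:PS} is one with $F=0$. A solution is strong if it is adapted to the augmented filtration of $B$.
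\end{definition}

The term $\kappa\Delta$ is the It\^o--Stratonovich corrector, and not an added viscosity. No regularity of $\rho$ is assumed.

\section{Proof of Theorem \ref{thm:holder} and the linear theory}\label{sec:lin}

\subsection{A priori estimates}

Let $\rho$ be as in Theorem \ref{thm:holder}. Fix an even integer $p\ge4$ and set
\[
y_j(t)=\|\Delta_j\rho_t\|_{\bL^p},\qquad z_j(t)=\sum_{i\ge0}2^{-|i-j|}y_i(t),\qquad\nu_j=4^j\,\fb(2^{j+3}).
\]
Both $y_j$ and $z_j$ are bounded by $CM$. Let $j_0\ge1$ satisfy $2^{j_0}\ge R_0$. The quadratic variation of $\Delta_j\rho(x)$ has rate
\[
\Gamma_j(x):=\sum_m\big|\Delta_j\dv(\sigma_m\rho)(x)\big|^2.
\]
The next lemma shows that $\Gamma_j$ is close to the part of the corrector generated by the low modes alone. The part generated by the high modes is left over and acts as a true diffusion.

\begin{lemma}\label{lem:QV}
Let $j\ge j_0$, $R=2^{j+3}$ and $v=\Delta_j\rho$. Then
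\[
\Big\|\Gamma_j-\nabla v\cdot Q_{(0,R]}(0)\nabla v\Big\|_{\bL^{p/2}}\le C_d\,\alpha\,\nu_j\,z_j^2.
\]
\end{lemma}

\begin{proof}
Write $\Gamma_j=\Gamma^{\rm lo}+\Gamma^{\rm hi}$, according to whether $|k_m|\le R$ or $|k_m|>R$. All constants in this proof depend only on $d$.

\emph{Step 1: Low modes.} If $|k_m|\le R$, then $\Delta_j\dv(\sigma_m\rho)$ does not change when $\rho$ is replaced by $f=S_{j+4}\rho$. Put $\delta_zf(x)=f(x-z)-f(x)$. Since $\dv\sigma_m=0$,
\[
\Delta_j\dv(\sigma_m\rho)(x)=\int_{\R^d}\nabla\psi_j(z)\cdot\sigma_m(x-z)\,\delta_zf(x)\,\d z,\qquad
\nabla v(x)=\int_{\R^d}\nabla\psi_j(z)\,\delta_zf(x)\,\d z.
\]
With $Q=Q_{(0,R]}$, formula \eqref{eq:cov} gives
\[
\Gamma^{\rm lo}-\nabla v\cdot Q(0)\nabla v=\iint\nabla\psi_j(z)\cdot\big(Q(z-z')-Q(0)\big)\nabla\psi_j(z')\,\delta_zf\,\delta_{z'}f\,\d z\,\d z'.
\]
We have $|Q(z)-Q(0)|\le\frac12R^2\fa(R)|z|^2$ in operator norm, and $\|\delta_zf\|_{\bL^p}\le|z|\,\|\nabla f\|_{\bL^p}$. So the $\bL^{p/2}$ norm of the right-hand side is at most
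\[
R^2\fa(R)\|\nabla f\|_{\bL^p}^2\iint|\nabla\psi_j(z)||\nabla\psi_j(z')|\,|z-z'|^2|z||z'|\,\d z\,\d z'\lesssim\fa(R)\|\nabla f\|_{\bL^p}^2.
\]
Finally $\|\nabla f\|_{\bL^p}\lesssim\sum_{i\le j+4}2^iy_i\lesssim2^jz_j$ and $\fa(R)\le2\alpha\fb(R)$.

\emph{Step 2: High modes.} We have $\Delta_j\dv(\sigma_m\rho)(x)=\int\sigma_m\cdot V_x$, where $V_x(y)=\nabla\Psi_j(x-y)\rho(y)$. Let $i\ge j+3$ and $2^i<|k|\le2^{i+1}$. The coefficient $\hat V_x(k)$ involves only modes of $\rho$ within distance $2^{j+1}$ of $k$. It therefore does not change when $\rho$ is replaced by $\tilde\rho_i=\sum_{l=i-1}^{i+2}\Delta_l\rho$. By \eqref{eq:pars}, the monotonicity of $g$ and Parseval's identity,
\[
\Gamma^{\rm hi}(x)\le\sum_{i\ge j+3}g(2^i)\int_{\T^d}|\nabla\Psi_j(x-y)|^2\,\tilde\rho_i(y)^2\,\d y.
\]
By \eqref{eq:ab} and Assumption \ref{ass}, $2^{id}g(2^i)\lesssim\alpha\fb(2^i)\le\alpha\fb(R)$. Young's convolution inequality gives
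\[
\|\Gamma^{\rm hi}\|_{\bL^{p/2}}\lesssim\alpha\nu_j\sum_{i\ge j+3}2^{-d(i-j)}\|\tilde\rho_i\|_{\bL^p}^2\lesssim\alpha\nu_jz_j^2,
\]
where the last step uses $d\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Fix an even $p>20/\eta$, and put $s_0=1-\eta/4$ and $\mu=2-2\alpha$. We first require $\alpha\le\eta/8$, so that $s_0\le1-2\alpha$ and $s_0/\mu\le1/2$. Numbered constants $c_i,C_i$ will depend only on $d$ and $\eta$. Unnumbered ones may also depend on $M$ and the noise.

\emph{Step 1: A differential inequality.} Let $j\ge j_0$. The trigonometric polynomial $v=\Delta_j\rho$ is a bounded semimartingale, with
\[
\d v=(\kappa\Delta v-\Delta_j\dv F)\,\d t-\sum_m\Delta_j\dv(\sigma_m\rho)\,\d B^m.
\]
It\^o's formula and an integration by parts give, for a.e.\ $t$,
\begin{equation}\label{eq:ito}
\frac{\d}{\d t}y_j^p=\frac{p(p-1)}2\,\E\int v^{p-2}\big(\Gamma_j-2\kappa|\nabla v|^2\big)-p\,\E\int v^{p-1}\Delta_j\dv F.
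\end{equation}
By \eqref{eq:iso}, with $R=2^{j+3}$,
\[
2\kappa|\nabla v|^2=\nabla v\cdot Q_{(0,R]}(0)\nabla v+\tfrac{d-1}d\,\fb(R)|\nabla v|^2.
\]
We use the well-known inequality $\int v^{p-2}|\nabla v|^2\ge c_14^j\int v^p$; see \cite{Pla}. To check it, write $v=\dv V$ with $V=\nabla\Delta^{-1}v$, so that $\|V\|_{L^p}\lesssim2^{-j}\|v\|_{L^p}$, and estimate
\[
\int v^p=-(p-1)\int v^{p-2}\nabla v\cdot V\le(p-1)\Big(\int v^{p-2}|\nabla v|^2\Big)^{1/2}\|v\|_{L^p}^{(p-2)/2}\|V\|_{L^p}.
\]
Moreover $|\Delta_j\dv F|\le C2^j$. Inserting these facts and Lemma \ref{lem:QV} into \eqref{eq:ito}, we obtain
\[
\frac{\d}{\d t}y_j^p\le-2c_2\nu_jy_j^p+C_1\alpha\nu_j\,y_j^{p-2}z_j^2+C2^jy_j^{p-1}.
\]
By Young's inequality,
\[
\frac{\d}{\d t}y_j^p\le-c_2\nu_j\Big(y_j^p-\big(C_2\sqrt\alpha\,z_j+C2^j/\nu_j\big)^p\Big).
\]
We integrate over $[t/2,t]$ and recall from \eqref{eq:ab} that $\nu_j\gtrsim2^{\mu j}$. This gives
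\begin{equation}\label{eq:rec}
y_j(t)\le Ce^{-c2^{\mu j}t}+C_2\sqrt\alpha\sup_{t/2\le r\le t}z_j(r)+C2^{-j(1-2\alpha)}.
\end{equation}

\emph{Step 2: Closing the estimate.} For $N\ge1$ define
\[
w_j(t)=\min\big\{1+(t\wedge1)^{1/\mu}2^j,\,N\big\}^{s_0},\qquad X_N=\sup_{j\ge0,\ 0<t\le T}w_j(t)\,y_j(t).
\]
The truncation makes $X_N$ finite. For $r\in[t/2,t]$ we have $w_j(t)\le2\cdot2^{s_0|i-j|}w_i(r)$. Hence
\[
w_j(t)z_j(r)\le2X_N\sum_{n\in\Z}2^{-(1-s_0)|n|}=:C_3X_N.
\]
The first and last terms of \eqref{eq:rec}, multiplied by $w_j(t)$, are bounded uniformly in $j,t,N$. For the last one we use $s_0\le1-2\alpha$. The products $w_jy_j$ with $j<j_0$ are also uniformly bounded. Therefore $X_N\le C+C_2C_3\sqrt\alpha\,X_N$.

Set $\alpha_1=\min\{\eta/8,(2C_2C_3)^{-2}\}$. For $\alpha\le\alpha_1$ we get $X_N\le2C$, and letting $N\to\infty$,
\[
y_j(t)\le C(t\wedge1)^{-s_0/\mu}2^{-js_0}\le C(t\wedge1)^{-1/2}2^{-js_0}.
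\]

\emph{Step 3: H\"older norms.} Since $d/p<\eta/4$, Bernstein's inequality yields
\[
\big\|\,\|\rho_t\|_{C^{1-\eta/2}}\big\|_{L^p(\Omega)}\lesssim\sum_j2^{j(1-\eta/2+d/p)}y_j(t)\lesssim(t\wedge1)^{-1/2}.
\]
This implies the stated moment bound.

For continuity in time, note that $\sum_m\|\sigma_m\rho\|_{L^2}^2\le2d\kappa M^2$. The equation and the Burkholder--Davis--Gundy inequality give $\|\rho_t-\rho_r\|_{L^p(\Omega;H^{-2})}\lesssim|t-r|^{1/2}$ for $|t-r|\le1$. As $H^{-2}\subset B^{-4}_{\infty,\infty}$, interpolation gives
\[
\|f\|_{C^{1-\eta}}\lesssim\|f\|_{H^{-2}}^{\eta/10}\|f\|_{C^{1-\eta/2}}^{1-\eta/10}.
\]
So on any interval $[t_0,T]$ with $t_0>0$ we have $\E\|\rho_t-\rho_r\|_{C^{1-\eta}}^p\lesssim|t-r|^{p\eta/20}$, and $p\eta/20>1$. Kolmogorov's criterion provides a version with continuous paths in $C^{1-\eta}$. It is indistinguishable from $\rho$, because $\rho$ is continuous in $H^{-1}$.
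\end{proof}

\subsection{Energy spectrum, strong existence and pathwise uniqueness}

The next lemma rests on the equation for the energy spectrum used in \cite[Section 3.2]{GL}.

\begin{lemma}\label{lem:spec}
There is $\alpha_2=\alpha_2(d)>0$ with the following property. Let Assumption \ref{ass} hold with $\alpha\le\alpha_2$, let $\xi$ be a solution to \eqref{eq:lin} on $[0,\tau]$ with zero spatial mean, and put $\zeta=\nabla(-\Delta)^{-1}\xi$. Then on $[0,\tau]$
\[
\d\|\xi\|_{H^{-1}}^2\le\big(2\<F,\zeta\>-c\|\xi\|_{H^{-\alpha}}^2+C\|\xi\|_{H^{-1}}^2\big)\d t+\d\mathcal M,
\]
where $\mathcal M$ is a continuous martingale and $c,C>0$ depend only on the noise.
\end{lemma}

\begin{proof}
By It\^o's formula, \eqref{eq:pars} and the identity $2\kappa|k|^2=\sum_{l\ne0}g(|l|)|\Pi_lk|^2$, the drift of $|\hat\xi(k)|^2$ equals
\[
2\,{\rm Re}\big(-ik\cdot\hat F(k)\,\overline{\hat\xi(k)}\big)+\sum_{l\ne0}g(|l|)|\Pi_lk|^2\big(|\hat\xi(k-l)|^2-|\hat\xi(k)|^2\big).
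\]
Multiply by $q(k)=|k|^{-2}$, with $q(0)=0$, and sum over $k$. The series converge absolutely, since $q(k)|\Pi_lk|^2\le1$ and $\xi,F$ are bounded in $L^2$. The martingale parts converge to $\mathcal M=2\sum_m\int\<\sigma_m\xi,\zeta\>\d B^m$, whose quadratic variation is bounded. Since $\Pi_l(n+l)=\Pi_ln$, the total drift is
\[
2\<F,\zeta\>+\sum_{n\ne0}G(n)|\hat\xi(n)|^2,\qquad G(n):=\sum_{l\ne0}g(|l|)|\Pi_ln|^2\big(q(n+l)-q(n)\big).
\]
Put $R=4|n|$ and split the sum defining $G(n)$ into three ranges.
\begin{itemize}
\item For $|l|\le|n|/2$, we pair $l$ with $-l$ and use $q(n+l)+q(n-l)-2q(n)\lesssim|l|^2|n|^{-4}$. This range contributes at most $C_d\,\fa(R)$.
\item For $|n|/2<|l|\le R$, we use $|\Pi_ln|^2q(n+l)\le1$. This range contributes at most $64\,\fa(R)$.
\item For $|l|>R$ we have $q(n+l)\le q(n)/9$. By \eqref{eq:iso}, this range contributes at most $-\frac89\frac{d-1}d\fb(R)\le-\frac49\fb(R)$.
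\end{itemize}
If $\alpha$ is small enough in terms of $d$, then $G(n)\le-\frac14\fb(4|n|)$ whenever $4|n|\ge R_0$. By \eqref{eq:ab}, $G(n)\le-c|n|^{-2\alpha}+C|n|^{-2}$ for all $n\ne0$.
\end{proof}

\begin{proposition}\label{prop:PS}
Let Assumption \ref{ass} hold with $\alpha\le\alpha_2$, and let $\rho_0\in\cD_\Lambda$. Then \eqref{eq:PS} has a $\cD_\Lambda$-valued strong solution $\theta=\Phi(B)$ on $[0,T]$, where the measurable map $\Phi$ does not depend on the probability space. Any solution on $[0,\tau]$ with the same initial datum and noise coincides with $\Phi(B)$ on $[0,\tau]$.
\end{proposition}

\begin{proof}
We argue as in \cite[Section 3.1]{GL}, on the canonical space of $B$. The noise truncated to $|k_m|\le N$ generates a stochastic flow $X^N$ of volume preserving diffeomorphisms \cite{Kun}. The process $\theta^N_t=\rho_0\circ(X^N_t)^{-1}$ takes values in $\cD_\Lambda$. It satisfies the identity of Definition \ref{def} with $F=0$, the truncated noise, and a constant $\kappa_N\to\kappa$.

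A subsequence converges weakly in the space of progressively measurable elements of $L^2(\Omega\times[0,T]\times\T^d)$. The limit $\theta$ is $\cD_\Lambda$-valued almost everywhere. The integrals in Definition \ref{def} are bounded linear maps of the solution, and the discarded modes contribute $O(\fb(N)^{1/2})$ in $L^2(\Omega)$. So $\theta$ satisfies the identity for a.e.\ $t$. Its right-hand side defines a version with continuous paths in $H^{-2}$. This version lies in the compact set $\cD_\Lambda$ at all times, and is therefore continuous in $H^{-1}$.

We have obtained a measurable non-anticipating map $\Phi$, and $\Phi(B)$ is a solution on any other filtered space carrying $B$. Uniqueness follows by applying Lemma \ref{lem:spec} with $F=0$ to the difference of two solutions, and then Gr\"onwall's inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Given $d,\Lambda,s$, set
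\[
\eta=\min\Big\{\frac\beta{256},\frac{1-s}2\Big\},\qquad\alpha_0=\min\Big\{\alpha_1(d,\eta),\,\alpha_2(d),\,\frac\beta{16}\Big\}.
\]
In this section the noise is any one satisfying Assumption \ref{ass} with some $\alpha\le\alpha_0$. This covers both cases of the theorem. For $f\in\cD_\Lambda$, let $h(f)=(h^m(f))_m$ be the coefficients of $U[f]=\sum_mh^m(f)\sigma_m$, so that $|h(f)|=\|U[f]\|_\cH\in[0,\infty]$.

\subsection{A priori estimates and weak existence}

The flux $\rho U[\rho]$ of any solution is bounded in terms of $d$ and $\Lambda$. So part b) follows at once from Theorems \ref{thm:holder} and \ref{thm:caf}. We now verify \eqref{eq:CM}, in a form which allows the drift to be switched off.

\begin{lemma}\label{lem:CM}
Let $\tau\le T$ be a stopping time. Let $\rho$ be a $\cD_\Lambda$-valued solution to \eqref{eq:lin} on $[0,T]$ with $F_t=\mathbf 1_{\{t<\tau\}}\rho_tU[\rho_t]$. Then
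\[
\E\int_0^T\|\phi_{\rho_t}\|_{H^{5/2+\beta/8}}^{2+\beta/4}\,\d t+\E\int_0^T|h(\rho_t)|^2\,\d t\le C_T,
\]
where $C_T$ depends only on $T$, $\Lambda$, $s$ and the noise.
\end{lemma}

\begin{proof}
We have $(2+\beta/4)(1-\beta/4)\le2-\beta/4$, and every H\"older norm of $\rho_t$ is at least $1$. By \eqref{eq:sub}, Jensen's inequality and Theorem \ref{thm:holder},
\[
\E\|\phi_{\rho_t}\|_{H^{5/2+\beta/8}}^{2+\beta/4}\lesssim\big(\E\|\rho_t\|_{C^{1-\eta}}^2\big)^{1-\beta/8}\lesssim(t\wedge1)^{-1+\beta/8},
\]
which is integrable. Since $d\le3$ and $\alpha\le\beta/8$, \eqref{eq:H} gives $|h(f)|\lesssim\|\phi_f\|_{H^{5/2+\beta/8}}$.
\end{proof}

Let $\theta=\Phi(B)$ be the passive scalar of Proposition \ref{prop:PS}, on a reference space with probability $\P^0$. By Lemma \ref{lem:CM} with $\tau=0$, we can define the strictly positive local martingale
\[
Z_t=\exp\Big(\int_0^th(\theta_r)\cdot\d B_r-\frac12\int_0^t|h(\theta_r)|^2\,\d r\Big),\qquad t\le T.
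\]
For a continuous $\cD_\Lambda$-valued path $f$, put
\[
\tau_n(f)=T\wedge\inf\Big\{t:\int_0^t|h(f_r)|^2\,\d r\ge n\Big\}.
\]

\begin{proposition}\label{prop:exist}
We have $\E^0Z_T=1$ and $\E^0[Z_T\log Z_T]\le C_T/2$. Under the measure $Z_T\P^0$, the process $\theta$ solves System \ref{sys} with driving Brownian motions $B-\int_0^\cdot h(\theta_r)\,\d r$.
\end{proposition}

\begin{proof}
Write $\tau_n=\tau_n(\theta)$. By Novikov's criterion, $\P^n=Z_{\tau_n}\P^0$ is a probability measure. By Girsanov's theorem, $B^{(n)}=B-\int_0^{\cdot\wedge\tau_n}h(\theta_r)\,\d r$ is a sequence of independent Brownian motions under $\P^n$.

Substitute this into Definition \ref{def} and use
\[
\sum_mh^m(\theta)\<\theta\sigma_m,\nabla\varphi\>=\<\theta U[\theta],\nabla\varphi\>.
\]
We find that, under $\P^n$, $\theta$ solves \eqref{eq:lin} driven by $B^{(n)}$ with $F=\mathbf 1_{\{t<\tau_n\}}\theta U[\theta]$. Lemma \ref{lem:CM} applies under $\P^n$ and gives
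\[
\E^0[Z_{\tau_n}\log Z_{\tau_n}]=\frac12\,\E^n\int_0^{\tau_n}|h(\theta_r)|^2\,\d r\le\frac{C_T}2.
\]
Thus $(Z_{\tau_n})_n$ is uniformly integrable. It converges almost surely to $Z_T$, so $\E^0Z_T=1$, and the entropy bound follows from Fatou's lemma. We may now repeat the same substitution without stopping, which proves the last claim.
\end{proof}

\subsection{Uniqueness in law}

\begin{proposition}\label{prop:law}
Let $\rho$ be any solution to System \ref{sys} on $[0,T]$. For every bounded measurable function $\Xi$ on $C([0,T];\cD_\Lambda)$,
\begin{equation}\label{eq:law}
\E\,\Xi(\rho)=\E^0[\Xi(\theta)Z_T].
\end{equation}
\end{proposition}

\begin{proof}
Let $\rho$ be driven by $B$ under $\P$, and write $\tau_n=\tau_n(\rho)$. Define
\[
\frac{\d\Q_n}{\d\P}=\exp\Big(-\int_0^{\tau_n}h(\rho_r)\cdot\d B_r-\frac12\int_0^{\tau_n}|h(\rho_r)|^2\,\d r\Big),\qquad\tilde B=B+\int_0^{\cdot\wedge\tau_n}h(\rho_r)\,\d r.
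\]
Then $\Q_n$ is a probability measure equivalent to $\P$, and $\tilde B$ is a sequence of independent Brownian motions under it. On $[0,\tau_n]$, $\rho$ solves the linear equation \eqref{eq:PS} driven by $\tilde B$.

By Proposition \ref{prop:PS}, $\rho$ coincides on $[0,\tau_n]$ with $\tilde\theta=\Phi(\tilde B)$. In particular $\tau_n=\tau_n(\tilde\theta)$, and
\[
\frac{\d\P}{\d\Q_n}=\exp\Big(\int_0^{\tau_n}h(\tilde\theta_r)\cdot\d\tilde B_r-\frac12\int_0^{\tau_n}|h(\tilde\theta_r)|^2\,\d r\Big).
\]
The law of $(\tilde\theta,\tilde B)$ under $\Q_n$ is that of $(\theta,B)$ under $\P^0$. Hence
\[
\E\big[\Xi(\rho)\mathbf 1_{\{\tau_n(\rho)=T\}}\big]=\E^0\big[\Xi(\theta)Z_T\mathbf 1_{\{\tau_n(\theta)=T\}}\big].
\]
By Lemma \ref{lem:CM}, both indicators increase to $1$ almost surely. Letting $n\to\infty$ gives \eqref{eq:law}.
\end{proof}

Propositions \ref{prop:exist} and \ref{prop:law} give weak existence and uniqueness in law. The laws of $\rho$ and $\theta$ are equivalent because $Z_T>0$. Relative entropy does not increase under measurable maps, so the two relative entropies are bounded respectively by
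\[
\E^0[Z_T\log Z_T]\le\frac{C_T}2\qquad\text{and}\qquad-\E^0\log Z_T=\frac12\,\E^0\int_0^T|h(\theta_r)|^2\,\d r\le\frac{C_T}2.
\]
This proves part a).

\subsection{Pathwise uniqueness and stability}\label{sec:path}

Let $\rho^1,\rho^2$ be solutions to System \ref{sys} driven by the same $B$, with possibly different initial data. Write $U^i=U[\rho^i]$ and
\[
N_t=1+\|\phi_{\rho^1_t}\|_{H^{5/2}}+\|\phi_{\rho^2_t}\|_{H^{5/2}}.
\]
The difference $\xi=\rho^1-\rho^2$ has zero mean and solves \eqref{eq:lin} with $F=\xi U^1+\rho^2(U^1-U^2)$. By part b), both densities are H\"older continuous for $t>0$.

Let $\zeta=\nabla(-\Delta)^{-1}\xi$. Then $\xi=-\dv\zeta$, and $\|\zeta\|_{L^3}\lesssim\|\xi\|_{H^{-1/2}}$ because $H^{1/2}\subset L^3$. Since $\zeta$ is a gradient and $\dv U^1=0$,
\[
\<\xi U^1,\zeta\>=\int\zeta\cdot\nabla(U^1\cdot\zeta)=\int\zeta\cdot(\nabla U^1)\zeta\le\|\nabla U^1\|_{L^3}\|\zeta\|_{L^3}^2\lesssim N_t\|\xi\|_{H^{-1/2}}^2.
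\]
By \eqref{eq:stab},
\[
\<\rho^2(U^1-U^2),\zeta\>\le\Lambda\|U^1-U^2\|_{L^{3/2}}\|\zeta\|_{L^3}\lesssim N_t\|\xi\|_{H^{-1/2}}^2.
\]
Interpolation gives
\[
\|\xi\|_{H^{-1/2}}\le\|\xi\|_{H^{-1}}^\vartheta\|\xi\|_{H^{-\alpha}}^{1-\vartheta},\qquad\frac1\vartheta=2+\frac{2\alpha}{1-2\alpha}\le2+\frac\beta4.
\]
Using Young's inequality to absorb the $H^{-\alpha}$ norm in Lemma \ref{lem:spec}, we obtain
\[
\d\|\xi\|_{H^{-1}}^2\le CN_t^{2+\beta/4}\|\xi\|_{H^{-1}}^2\,\d t+\d\mathcal M.
\]
Set $Y_t=C\int_0^tN_r^{2+\beta/4}\,\d r$. By Lemma \ref{lem:CM}, $\E Y_T$ is bounded uniformly in the initial data, and $e^{-Y_t}\|\xi_t\|_{H^{-1}}^2$ is a nonnegative supermartingale. The maximal inequality and Markov's inequality give, for every $R\ge1$,
\[
\P\Big(\sup_{t\le T}\|\rho^1_t-\rho^2_t\|_{H^{-1}}^2>Re^R\,\|\rho^1_0-\rho^2_0\|_{H^{-1}}^2\Big)\le\frac{1+\E Y_T}R.
\]
This proves pathwise uniqueness and continuity in the initial datum. Weak existence and pathwise uniqueness imply that the solution is strong, by the Yamada--Watanabe theorem in the form of \cite{Kur}. The proof of Theorem \ref{thm:main} is complete. \qed

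\section{Proof of Proposition \ref{prop:MA}}\label{sec:MA}

This section is deterministic, and all constants depend only on $d$ and $\Lambda$. We use the fact that the cofactor matrix of a Hessian has divergence free rows.

\begin{proof}[Proof of \eqref{eq:stab}]
By Theorem \ref{thm:caf}, the matrices $A=I+D^2\phi_f$ and $A'=I+D^2\phi_{f'}$ are continuous and positive definite. Let $w=\phi_f-\phi_{f'}$ and $A_\lambda=\lambda A+(1-\lambda)A'$. Then
\[
f-f'=\mathcal A:D^2w,\qquad\mathcal A:=\int_0^1\cof A_\lambda\,\d\lambda.
\]
The concavity of $\log\det$ gives $\det A_\lambda\ge\Lambda^{-1}$. So $\mathcal A\ge(\Lambda\sT)^{-1}I$, where $\sT=\tr(A+A')$. We multiply the equation by $w$ and integrate by parts; for $C^2$ potentials this is justified by mollification. We get
\[
\int\frac{|\nabla w|^2}{\sT}\le\Lambda\,|\<f-f',w\>|\le\Lambda\|\nabla w\|_{L^{3/2}}\|\nabla\Delta^{-1}(f-f')\|_{L^3}.
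\]
By H\"older's inequality, $\|\nabla w\|_{L^{3/2}}^2\le\|\sT\|_{L^3}\int|\nabla w|^2/\sT$. Therefore
\[
\|\nabla w\|_{L^{3/2}}\le\Lambda\|\sT\|_{L^3}\|\nabla\Delta^{-1}(f-f')\|_{L^3}.
\]
We conclude by applying the embedding $H^{1/2}\subset L^3$ to both factors.
\end{proof}

For \eqref{eq:sub} we begin with smooth densities.

\begin{lemma}\label{lem:lip}
Let $f\in\cD_\Lambda$ be smooth and let $L=1+\|\nabla f\|_{L^\infty}$. Then
\[
\|\phi_f\|_{H^{2+\sigma}}\lesssim L^{\sigma+(1-\beta)/2},\qquad0\le\sigma\le1.
\]
\end{lemma}

\begin{proof}
Let $A=I+D^2\phi_f$, $\sT=\tr A>0$ and $E_k=A^{-1/2}(\partial_kA)A^{-1/2}$. Matrices carry the Hilbert--Schmidt norm.

\emph{Step 1: A reverse Poincar\'e inequality.} Applying the Laplacian to $\log\det A=\log f$ gives
\[
\sum_k|E_k|^2=A^{-1}:D^2\sT-\Delta\log f.
\]
Multiply by $f\sT^2$ and integrate. Since $fA^{-1}=\cof A$, the first term on the right becomes $-2\int\sT\,\nabla\sT\cdot(\cof A)\nabla\sT\le0$. Hence
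\[
\int f\,\sT^2\sum_k|E_k|^2\le\int\sT^2\frac{|\nabla f|^2}f+2\int\sT\,\nabla\sT\cdot\nabla f.
\]
We also have $|\partial_k\sT|=|\tr(AE_k)|\le\sT|E_k|$. It follows that
\[
\Lambda^{-1}\|\nabla\sT\|_{L^2}^2\le\Lambda L^2\|\sT\|_{L^2}^2+2L\|\sT\|_{L^2}\|\nabla\sT\|_{L^2},
\]
and so
\begin{equation}\label{eq:rev}
\|\nabla\sT\|_{L^2}\le3\Lambda L\,\|\sT\|_{L^2}.
\end{equation}

\emph{Step 2: The $L^2$ bound.} Let $j$ be the least integer with $2^j\ge6\Lambda L$. By \eqref{eq:rev},
\[
\|\sT-S_j\sT\|_{L^2}\le2^{-j}\|\nabla\sT\|_{L^2}\le\tfrac12\|\sT\|_{L^2}.
\]
Since $\sT=d+\Delta\phi_f$ is positive, $\|S_j\sT\|_{L^1}\lesssim\|\sT\|_{L^1}=d$. The $C^{1,\beta}$ bound of Theorem \ref{thm:caf} gives $\|S_j\sT\|_{L^\infty}\lesssim2^{j(1-\beta)}$. Thus
\[
\|\sT\|_{L^2}^2\le4\|S_j\sT\|_{L^1}\|S_j\sT\|_{L^\infty}\lesssim L^{1-\beta}.
\]
As $\|\phi_f\|_{H^2}\le\|\sT\|_{L^2}$ and $\|\phi_f\|_{H^3}=\|\nabla\sT\|_{L^2}$, this and \eqref{eq:rev} prove the cases $\sigma=0$ and $\sigma=1$. The others follow by interpolation.
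\end{proof}

\begin{proof}[Proof of \eqref{eq:sub}]
Set $\eta=\beta/256$, $\sigma=\frac12+\frac\beta8$ and $K=\|f\|_{C^{1-\eta}}\ge1$; we may assume $K<\infty$. For $\ell\in(0,1]$ let $f_\ell\in\cD_\Lambda$ be the convolution of $f$ with a standard nonnegative mollifier at scale $\ell$. Write $\phi_\ell=\phi_{f_\ell}$ and $L_\ell=K\ell^{-\eta}$. Then
\[
1+\|\nabla f_\ell\|_{L^\infty}\lesssim L_\ell,\qquad\|f_\ell-f\|_{L^\infty}\lesssim\ell L_\ell.
\]
Let $w_\ell=\phi_\ell-\phi_{\ell/2}$. Lemma \ref{lem:lip} bounds the $H^3$ norms of $\phi_\ell$, $\phi_{\ell/2}$ and $w_\ell$ by $CL_\ell^{3/2}$. The Sobolev--Poincar\'e inequality and \eqref{eq:stab} give
\[
\|w_\ell\|_{L^2}\lesssim\|\nabla w_\ell\|_{L^{3/2}}\lesssim L_\ell^{3/2}\,\ell L_\ell.
\]
We interpolate between $L^2$ and $H^3$. Since $\frac18\le\frac{1-\sigma}3\le\frac16$ and $\eta\le\frac1{32}$,
\begin{equation}\label{eq:tel}
\|w_\ell\|_{H^{2+\sigma}}\lesssim L_\ell^{3/2}(\ell L_\ell)^{(1-\sigma)/3}\le L_\ell^2\,\ell^{1/8}\le K^2\ell^{1/16}.
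\end{equation}
Choose $\ell_0=K^{-32}$. The sum of \eqref{eq:tel} over $\ell=2^{-n}\ell_0$, $n\ge0$, is bounded by a constant. Hence $\phi_{2^{-n}\ell_0}$ converges in $H^{2+\sigma}$, and its limit is $\phi_f$ by the continuity of $f\mapsto\phi_f$.

Finally $L_{\ell_0}=K^{1+\beta/8}$ and $\sigma+\frac{1-\beta}2=1-\frac{3\beta}8$. By Lemma \ref{lem:lip},
\[
\|\phi_f\|_{H^{2+\sigma}}\lesssim1+\|\phi_{\ell_0}\|_{H^{2+\sigma}}\lesssim K^{(1+\beta/8)(1-3\beta/8)}\le K^{1-\beta/4}.\qedhere
\]
\end{proof}

\section{Open problems and future directions}\label{sec:open}

Theorem \ref{thm:holder} needs no lower bound on the density, but Proposition \ref{prop:MA} does. We expect the noise to fill any vacuum region immediately, which suggests the following.

\begin{conjecture}
For the noise \eqref{eq:L}, equation \eqref{eq:SSG} is well posed in law in the class of bounded nonnegative densities of unit mass.
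\end{conjecture}

A proof would require quantitative lower bounds on $\rho_t$ as $t\to0$. It would also be a first step towards the setting of \cite{BB}, where the physical domain is bounded and $\rho_0$ has compact support in $\R^3$.

Our threshold $\alpha_0$ is far from optimal. We do not know whether one fixed Kraichnan noise \eqref{eq:K} works for all $\Lambda$. Finally, our constants degenerate as the intensity $\eps$ tends to zero. Whether the solutions then converge, and so select a weak solution of \eqref{eq:SG}, is a question we leave open.

\end{document}
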